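\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\Ppoly}{\mathsf{P}/\mathsf{poly}}
\newcommand{\Circuit}{\mathsf{Circuit}}
\newcommand{\Samp}{\mathsf{Samp}}
\newcommand{\MCSP}{\mathsf{MCSP}}
\newcommand{\WMCSP}{\mathsf{WMCSP}}
\newcommand{\MSSP}{\mathsf{MSSP}}
\newcommand{\ttable}{\mathsf{tt}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator*{\E}{\mathbb{E}}

\title{Beyond Membership Queries:\\ Hardness Magnification and Learning from Samples}
\author{Claude}
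\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, Hirahara, Oliveira, Pich, Rajgopal, and Santhanam proved that slightly superlinear circuit lower bounds for gap versions of $\MCSP$ are equivalent to the non-existence of natural proofs, and to the hardness of learning circuits with membership queries over the uniform distribution. We ask how far this equivalence extends:

\medskip
\noindent -- \emph{Are the membership queries and the uniform distribution needed?}

\noindent -- \emph{Can the worst-case version of $\MCSP$ be taken with a smaller gap?}
\medskip

We show that neither the queries nor the uniform distribution is needed. Natural properties against polynomial-size circuits give subexponential-size circuits that learn \emph{every} distribution with a polynomial-size sampler, from independent samples alone. In particular, they give learning from random examples. This settles, for non-uniform learners of general circuits, a problem open since the work of Carmosino, Impagliazzo, Kabanets, and Kolokolova. It also yields non-naturalizing magnification theorems for weighted $\MCSP$ and for the minimum sampler size problem.

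Two oracles mark the limits of relativizing arguments. Such arguments cannot narrow the gap in worst-case $\MCSP$ by a superpolynomial factor, and they cannot make our learner uniform.
\end{abstract}

\section{Introduction}

Hardness magnification \cite{OS18} derives major separations from barely superlinear lower bounds for problems such as the minimum circuit size problem $\MCSP$. Part of its appeal is that it seems to escape the natural proofs barrier \cite{RR97}. Chen, Hirahara, Oliveira, Pich, Rajgopal, and Santhanam \cite{CHO} made this precise: for suitable versions of $\MCSP$, the weak lower bound holds if and only if natural proofs do not exist. This paper strengthens their theorem.

\subsection{Natural Proofs and Membership Queries}

Write $N=2^n$. By \cite[Theorem 1]{CHO}, the non-existence of natural properties against polynomial-size circuits is equivalent to each of the following:
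\begin{itemize}
\item an $N^{1+\eps}$ circuit lower bound for approximate $\MCSP[(n^c,0),(2^{n^\gamma},n^{-c})]$;
\item an $N^{1+\eps}$ circuit lower bound for worst-case $\MCSP[n^c,2^n/n^c]$;
\item hardness of learning polynomial-size circuits by subexponential-size circuits, over the uniform distribution and with non-adaptive membership queries;
\item the existence of subexponentially secure non-uniform pseudorandom functions (PRFs).
\end{itemize}
All of these statements concern non-uniform computation. The proof rests on the learner of Carmosino, Impagliazzo, Kabanets, and Kolokolova \cite{CIKK}, which evaluates the target at correlated points of its own choosing. This raises two questions.

\begin{itemize}
\item[\textbf{Q1.}] \emph{Removing the queries.} Does a natural property suffice for learning from random examples? This is posed as an open problem in \cite{GK23}; see also \cite{Kar24}. Does it suffice when the distribution is unknown, or when there are no labels?
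\item[\textbf{Q2.}] \emph{Extending the parameters.} Does a lower bound for $\MCSP[n^c,2^{n^\gamma}]$ also refute natural proofs? This is asked in \cite[Section 1.4]{CHO}.
\end{itemize}

\noindent\textbf{Previous work.} Earlier results on Q1 keep the queries or assume more than a natural property. Binnendyk et al.\ \cite{BCK} learn over samplable distributions from a strongly useful natural property, with membership queries. Pich \cite{Pic20} learns from uniform examples given an algorithm for a succinct version of $\MCSP$. Hirahara and Nanashima \cite{HN21} learn from examples over samplable distributions if all of $\mathsf{NP}$ is easy on average. Goldberg and Kabanets \cite{GK23} do so if $\mathsf{MKTP}$ is easy on average (for a known sampler) or if $\mathsf{MK^tP}$ is (for an unknown one). Worst-case distribution learning is known if time-bounded Kolmogorov complexity can be approximated efficiently \cite{HN25}. The learners in \cite{HN21,GK23,HN25} are uniform, and those in \cite{HN21,GK23} tolerate arbitrary labels, so our results do not subsume them. Their hypotheses, however, are not known to follow from the existence of natural properties. See \cite{GNO26} for a survey.

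\subsection{Stronger Equivalences}

We answer Q1 positively in the setting of \cite{CHO}. Let $\Samp[s]$ be the class of distributions sampled by circuits of size $s$. \emph{Weighted} $\MCSP$, written $\WMCSP$, is approximate $\MCSP$ with errors measured under a distribution that is part of the input. The \emph{minimum sampler size problem} $\MSSP$ asks whether a table of probabilities has a small sampler. Definitions appear in Section~\ref{s:prelim}.

\begin{theorem}[Equivalences without Queries]\label{t:main}
The following statements are equivalent to each other, and hence to all five statements of \emph{\cite[Theorem 1]{CHO}}. In \emph{(a)--(f)}, the constants $c\ge1$, $0<\gamma<1$ and $\eps>0$ are existentially quantified.
\begin{itemize}
\item[\emph{(a)}] \textbf{Hardness of weighted MCSP.}
$\WMCSP[n^c,2^{n^\gamma},n^{-c}]\notin\Circuit[N^{1+\eps}]$.
\item[\emph{(b)}] \textbf{Hardness of minimum sampler size.}
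$\MSSP[n^c,2^{n^\gamma},n^{-c}]\notin\Circuit[N^{1+\eps}]$.
\item[\emph{(c)}] \textbf{Hardness of learning from random examples.}
Learners of size $2^{n^\gamma}$ cannot learn $\Circuit[n^c]$ to error $n^{-c}$ from uniformly random examples.
\item[\emph{(d)}] \textbf{Hardness of optimal prediction.}
Learners of size $2^{n^\gamma}$ cannot, from samples of an unknown $(X,Y)\in\Samp[n^c]$ over $\zo^n\times\zo$, find a circuit $h$ with
\[\Pr[h(X)\ne Y]\le\min_{g\colon\zo^n\to\zo}\Pr[g(X)\ne Y]+n^{-c}.\]
\item[\emph{(e)}] \textbf{Hardness of distribution learning.}
Learners of size $2^{n^\gamma}$ cannot, from samples of an unknown $P\in\Samp[n^c]$ over $\zo^n$, find a next-bit model $Q$ with $\KL(P\|Q)\le n^{-c}$.
\item[\emph{(f)}] \textbf{Existence of non-uniform weak PRFs.}
For infinitely many $n$, there is a distribution over $\Circuit[n^c]$ that no circuit of size $2^{n^\gamma}$, given uniformly random examples, distinguishes from a random function with advantage more than $1/10$.
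\item[\emph{(g)}] \textbf{Non-existence of natural properties.}
For some $d\ge1$, no $\Ppoly$-natural property is useful against $\Circuit[n^d]$.
\end{itemize}
\end{theorem}

The new content is that each of (a)--(f) implies (g). We comment on the main cases.

\begin{itemize}
\item[(c) $\to$ (g):] Natural proofs give learning from random examples. Together with \cite{CHO}, this shows that membership queries do not help in learning general circuits non-uniformly in subexponential size over the uniform distribution.
\item[(a) $\to$ (g):] Approximate $\MCSP$ is the special case of $\WMCSP$ with uniform weights. So the non-naturalizing magnification theorem of \cite{CHO} holds under a weaker lower bound. The function in a YES instance is arbitrary outside the support of the weights, so queries there carry no information.
\item[(e) $\to$ (c):] Xiao \cite{Xia10} showed that learning distributions, in the sense of \cite{KMR}, is at least as hard as PAC learning over samplable distributions. In our regime the converse holds, even for the uniform distribution.
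\item[(f) $\to$ (g):] Together with \cite{CHO}, weak PRFs imply strong PRFs even if the keys cannot be sampled efficiently.
\end{itemize}

These implications follow from one quantitative result. An \emph{$(m,\sigma,T)$-property} is a circuit of size at most $T$ on $2^m$ inputs that accepts at least half of all strings and rejects the truth table of every $m$-variable function in $\Circuit[\sigma]$.

\begin{theorem}[Learning from Samples]\label{t:learn}
There is a constant $a$ for which the following holds. Let $s\ge\max\{n,2\}$ and $0<\eps\le1/2$, and let $R$ be an $(m,\sigma,T)$-property with $\sigma\ge(ms/\eps)^a$. There is a learner of size $(2^mTs/\eps)^a$ that, from samples of any $P\in\Samp[s]$ over $\zo^n$, outputs with probability at least $1-2^{-s}$ a next-bit model $(q_1,\dots,q_n)$ such that
\[\E_{x\sim P}\big[(q_i(x_{<i})-p_i(x_{<i}))^2\big]\le\eps\qquad\text{for all }i\le n,\]
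where $p_i(z)=\Pr_{x\sim P}[x_i=1\mid x_{<i}=z]$. The learner is a uniform algorithm given $R$ and $(ms/\eps)^a$ bits of advice that do not depend on $P$.
\end{theorem}

\begin{corollary}\label{c:poly}
If a $\Ppoly$-natural property is useful against $\Circuit[2^{\delta n}]$ for some $\delta>0$, for instance if $\MCSP\in\Ppoly$, then learners as in Theorem~\ref{t:learn} exist with size $\poly(s/\eps)$.
\end{corollary}

\noindent\textbf{Techniques.} A natural property breaks any generator $G$ whose code is known: place $G$ in the tree of Goldreich, Goldwasser, and Micali \cite{GGM} and apply a hybrid argument \cite{RR97}. The distinguisher has to evaluate $G$ on the levels that follow the hybrid step. A learner that sees only samples cannot do this. It also cannot draw other hard generators, since these need not be samplable.

Our main idea is to allow a different generator on each level, and to fill the later levels with those that make the property \emph{most likely to accept}. This maximum has to drop at some level. By maximality, it drops whichever generator is placed there. The result is a single test that breaks all small generators from samples (Lemma~\ref{l:dist}).

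The remaining steps adapt known ideas. Hashing both the output and the seed of a sampler, as in \cite{HILL}, turns this test into one that compares entropies. A boosting procedure in the style of \cite{TTV} then gives a predictor, using the link between pseudoentropy and unpredictability from \cite{VZ12}. Passing from distinguishers to learners goes back to \cite{BFKL}, and fixing one distinguisher non-uniformly for all targets appears in \cite{OS17}.

\subsection{Two Relativization Barriers}

We do not settle Q2 in the unrelativized world, but we show that a positive answer has no relativizing proof.

\begin{theorem}[Barrier to a Smaller Gap]\label{t:gap}
Let $w(n)=n^{\omega(1)}$ with $1\le w(n)\le2^{n/2}$. There is an oracle $\cO$ such that some $\mathsf{P}^{\cO}$-natural property is useful against $\Circuit^{\cO}[n^d]$ for every $d$, while $\MCSP^{\cO}[n^3,2^n/w(n)]$ has no $\cO$-circuits of size $\poly(N)$.
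\end{theorem}

Lowering the second threshold only makes the problem harder, so this covers $\MCSP[n^c,2^{n^\gamma}]$ for $c\ge3$. The threshold $2^n/n^{O(1)}$ in \cite{CHO} is thus the best that relativizing proofs can give. Our proof of Theorem~\ref{t:learn} relativizes, and the next result shows that such a proof cannot do without advice.

\begin{theorem}[Barrier to Uniformity]\label{t:unif}
There is an oracle $\cO$ such that some $\mathsf{P}^{\cO}$-natural property is useful against $\Circuit^{\cO}[n^d]$ for every $d$, while no uniform randomized $\cO$-algorithm running in time $2^{n/4}$ learns $\Circuit^{\cO}[3n]$ to error $1/10$ from uniformly random examples.
\end{theorem}

Related oracle results appear in \cite{Xia10,HN21,BKL} for learning over unsamplable distributions, and in \cite{RS22} for meta-complexity. The sparse oracle behind Theorem~\ref{t:gap} is in the same spirit.

\subsection{Concluding Remarks and Open Problems}

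For general circuits and non-uniform learners, a natural property is as strong as the ability to learn any efficient source from its samples. Three questions remain. First, our tree has large depth, so it says nothing about learning $\mathsf{AC}^0[p]$ from random examples \cite[Problem 5.1]{GNO26}. Some restriction on the circuit class is needed under lattice assumptions \cite{Kar24}. Second, item (d) allows any samplable label noise, and we do not know how to handle adversarial noise. Third, can non-relativizing methods for $\MCSP$, such as those of \cite{Gaj26}, get past Theorem~\ref{t:gap} or Theorem~\ref{t:unif}?

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

Circuits use arbitrary gates of fan-in two, and size is the number of gates. We write $\ttable(f)$ for the truth table of $f$, $U_k$ for the uniform distribution on $\zo^k$, and $P^t$ for $t$ independent samples of $P$. Statistical distance is $\Delta$. Shannon entropy $H$ and $\log$ are in base $2$, and $\KL$ divergence uses natural logarithms. Upper bounds and learners must work for all large $n$, so hardness means failure for infinitely many $n$.

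\subsection{Samplers and Learners}

$\Samp[s]$ consists of the distributions $S(U_s)$, where $S$ has $s$ inputs, at most $s$ gates, and at most $s$ outputs. Each point in the support of such a distribution has probability at least $2^{-s}$.

A \emph{next-bit model} is a tuple of circuits $q_i\colon\zo^{i-1}\to[0,1]$, $i\le n$, with outputs written in binary. It defines the distribution in which bit $i$ is $1$ with probability $q_i(x_{<i})$. Its size counts gates and output bits. A model of size $S$ can be sampled, and its probabilities can be computed exactly, by circuits of size $\poly(S)$.

A \emph{learner of size $S$} is a randomized circuit with at most $S$ gates and at most $S$ input bits. It receives independent samples and outputs the description of a hypothesis of size at most $S$. Unless stated otherwise, it must succeed with probability at least $2/3$ on every target.

\subsection{Natural Properties, MCSP, and its Variants}

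A \emph{$\Ppoly$-natural property useful against $\Circuit[\sigma(n)]$} is a family of circuits $R_n$ of size $2^{O(n)}$ on $2^n$ inputs. For large $n$, $R_n$ must accept a $2^{-O(n)}$ fraction of strings and reject $\ttable(f)$ for all $f\in\Circuit[\sigma(n)]$.

\begin{lemma}\label{l:amp}
Given such a property, there is a constant $b$ such that a $(bn,\sigma(n)-2,2^{2bn})$-property exists for every large $n$.
\end{lemma}
\begin{proof}
Choose $b$ so that $R_n$ has size at most $2^{(b-1)n}$ and density at least $2^{-(b-1)n}$. Cut a table of length $2^{bn}$ into blocks of length $2^n$, and accept if $R_n$ accepts some block. A random table is accepted with probability at least $1-1/e$. Each block is a restriction of the function, and restricting adds at most two constant gates.
\end{proof}

$\MCSP[s,t]$ asks to distinguish truth tables of functions in $\Circuit[s]$ from those outside $\Circuit[t]$. In the next definition, the \emph{table} of a distribution on $\zo^n$ lists its $N$ probabilities, which are required to be multiples of $2^{-s}$.

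\begin{definition}
An instance of $\WMCSP[s,t,\alpha]$ consists of $\ttable(f)$ and the table of a distribution $\mu$.
\begin{itemize}
\item YES: $\mu\in\Samp[s]$, and some circuit of size $s$ agrees with $f$ on the support of $\mu$.
\item NO: $\Pr_{x\sim\mu}[C(x)\ne f(x)]>\alpha$ for every circuit $C$ of size $t$.
\end{itemize}
An instance of $\MSSP[s,t,\alpha]$ is the table of a distribution $P$.
\begin{itemize}
\item YES: $P\in\Samp[s]$.
\item NO: $\Delta(P,Q)>\alpha$ for every $Q\in\Samp[t]$ over $\zo^n$.
\end{itemize}
\end{definition}

For $s=n^c$ the instances have length $N^{1+o(1)}$. Fixing $\mu=U_n$ in $\WMCSP[s,t,\alpha]$ gives the approximate problem $\MCSP[(s,0),(t,\alpha)]$ of \cite{CHO}.

\subsection{Technical Results}

Hoeffding's inequality states that a sum of $t$ independent variables, each in an interval of length $\lambda$, exceeds its mean by $t\theta$ with probability at most $\exp(-2t\theta^2/\lambda^2)$. The same bound holds below the mean. In particular, a Hamming ball of relative radius $1/4$ in $\zo^N$ has measure at most $e^{-N/8}$.

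\begin{lemma}[Leftover hash lemma \cite{HILL}]\label{l:lhl}
Suppose $W\in\zo^k$ takes each value with probability at most $2^{-(\ell+2\kappa)}$. For a uniformly random $\ell\times k$ matrix $A$ over $\mathbb{F}_2$, we have $\E_A\Delta(AW,U_\ell)\le2^{-\kappa}$.
\end{lemma}

\begin{theorem}[{\cite[Theorem 1, (d)$\Rightarrow$(e)]{CHO}}]\label{t:prf}
Suppose that for some $d$ no $\Ppoly$-natural property is useful against $\Circuit[n^d]$. Then there is $c$ such that, for infinitely many $n$, some distribution over $\Circuit[n^c]$ cannot be distinguished from a random function with advantage more than $1/10$ by randomized oracle circuits of size $2^n$.
\end{theorem}

\section{Hardness Magnification and Natural Proofs}

We first derive Theorem~\ref{t:main} and Corollary~\ref{c:poly} from Theorem~\ref{t:learn}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We prove the chains
\[
\text{(g)}\Rightarrow\text{(f)}\Rightarrow\text{(c)}\Rightarrow\text{(d)}\Rightarrow\text{(g)},\qquad
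\text{(g)}\Rightarrow\text{(a)}\Rightarrow\text{(d)},\qquad
\text{(g)}\Rightarrow\text{(b)}\Rightarrow\text{(e)}\Rightarrow\text{(g)}.
\]
The implication (g)$\Rightarrow$(f) is Theorem~\ref{t:prf}, since an oracle circuit can draw its own examples. All others are proved in the contrapositive.

\medskip\noindent
(d)$\Rightarrow$(g) and (e)$\Rightarrow$(g): Suppose natural properties exist for every $d$. Fix $c$ and $\gamma$, and let $s=n^c$ and $\eps=n^{-O(c)}$. Apply Lemma~\ref{l:amp} at length $n'=\lceil n^{\gamma/2}\rceil$, with a constant $d$ so large that $(n')^d-2\ge(bn's/\eps)^a$ for large $n$. This is possible because $b$ is a constant once $d$ is fixed. Theorem~\ref{t:learn} then gives a learner of size $2^{O(n^{\gamma/2})}$.

For (d), take $\eps=n^{-2c}/4$. Let $q$ be the model for the last bit, and let $p(x)=\Pr[Y=1\mid X=x]$. Put $h(x)=1$ if and only if $q(x)\ge1/2$. Where $h$ differs from the optimal predictor, it loses $|2p-1|\le2|p-q|$. Its excess error is therefore at most $2\sqrt\eps=n^{-c}$.

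For (e), let $\rho$ be the largest power of two that is at most $n^{-c-1}/8$, and take $\eps=\rho^2$. Clip each $q_i$ to $[\rho,1-\rho]$, obtaining $q_i'$ with $\E(p_i-q_i')^2\le4\rho^2$. The divergence between bits of biases $p$ and $q'$ is at most $(p-q')^2/(q'(1-q'))$, which here is at most $2(p-q')^2/\rho$. The chain rule gives $\KL(P\|Q)\le8n\rho\le n^{-c}$.

\medskip\noindent
(c)$\Rightarrow$(d): If $f\in\Circuit[n^c]$ and $X$ is uniform, then $(X,f(X))\in\Samp[n^{c+1}]$ and the optimal error is $0$.

\medskip\noindent
(f)$\Rightarrow$(c): Run a learner of size $2^{n^{\gamma/2}}$, and accept if its hypothesis is correct on one fresh example. Every $f\in\Circuit[n^c]$ is accepted with probability at least $2/3-o(1)$. A random function is accepted with probability at most $1/2+o(1)$.

\medskip\noindent
(a)$\Rightarrow$(d): We learn and then verify, as in \cite[Section 4.1]{CHO}. Take a learner for $\Samp[n^{c+1}]$ of size $S=2^{n^{\gamma/2}}$. Using prefix sums of the table of $\mu$, a sample $(x,f(x))$ with $x\sim\mu$ can be drawn with $N\poly(n)$ gates. Run the learner on such samples and evaluate its hypothesis on all $N$ points. Compute the error under $\mu$ exactly, and accept if it is at most $n^{-c}$. This randomized circuit has size $N\poly(S)$. It never accepts a NO instance, and it accepts each YES instance with probability at least $2/3$.

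Its behavior depends only on $\mu$ and on the restriction of $f$ to the support of $\mu$. Among YES instances there are only $2^{\poly(n)}$ such pairs. By a union bound, an OR of $\poly(n)$ copies with suitably fixed coins accepts all of them. The total size is $N^{1+o(1)}$.

\medskip\noindent
(b)$\Rightarrow$(e): Proceed in the same way, learning a model $Q$ of size $S$ with $\KL(P\|Q)\le n^{-2c}$. Compute $\Delta(P,Q)$ exactly, and accept if it is at most $n^{-c}$. YES instances are accepted with probability at least $2/3$ by Pinsker's inequality. NO instances are never accepted, because $Q\in\Samp[\poly(S)]\subseteq\Samp[2^{n^\gamma}]$. There are $2^{\poly(n)}$ YES instances, so we can fix the coins as before.

\medskip\noindent
(g)$\Rightarrow$(a): Take $\gamma=1/2$ and $\mu=U_n$. Every $f\in\Circuit[n^c]$ gives a YES instance. There are $2^{2^{o(n)}}$ circuits of size $2^{\sqrt n}$, so a random $f$ gives a NO instance with probability $1-o(1)$. The negation of a circuit for the problem is thus a natural property useful against $\Circuit[n^c]$, for every $c$.

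\medskip\noindent
(g)$\Rightarrow$(b): Again take $\gamma=1/2$. For $f$ on $n-1$ variables, let $P_f$ be uniform on the graph of $f$. Its table is easy to compute from $\ttable(f)$, and $P_f\in\Samp[n^c]$ if $f\in\Circuit[(n-1)^c]$. The distance $\Delta(P_f,P_g)$ equals the relative Hamming distance between $f$ and $g$. Hence, for each $Q$, the functions $f$ with $\Delta(P_f,Q)\le n^{-c}$ lie in a ball of relative radius $1/4$. A union bound over $Q\in\Samp[2^{\sqrt n}]$ shows that almost every $f$ gives a NO instance. We obtain a natural property as above.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:poly}]
Apply Lemma~\ref{l:amp} at length $n'=\lceil C\log(s/\eps)\rceil$. For a large enough constant $C$ we have $2^{\delta n'}-2\ge(bn's/\eps)^a$. Theorem~\ref{t:learn} applies with $2^m,T\le\poly(s/\eps)$.
\end{proof}

\section{Learning from Samples}

This section proves Theorem~\ref{t:learn}. Throughout, $R$ is an $(m,\sigma,T)$-property and $M=2^m$.

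\subsection{One Distinguisher for All Generators}

\begin{lemma}\label{l:dist}
Let $1\le k\le u$ and $\sigma\ge6mku$. There is a randomized circuit $D$ of size $T+\poly(M,u)$ such that, for \textbf{every} circuit $G\colon\zo^k\to\zo^{k+1}$ of size at most $u$,
\[\Pr\big[D(U_{k+1}^M)=1\big]-\Pr\big[D(G(U_k)^M)=1\big]\ge\frac1{2mk}.\]
Moreover, $D$ can be constructed efficiently from $R$ and $\poly(m,u)$ bits of advice.
\end{lemma}

\begin{proof}
Call a circuit $G$ as in the statement a \emph{generator}, and let $L=mk$. For $0\le j\le L$, write $j=ik+\lambda$ with $0\le\lambda<k$. A \emph{$j$-array} is a family $(z_v)_{v\in\zo^i}$ of strings of length $k+\lambda$.

For $j<L$, \emph{applying} a generator $G$ to a $j$-array means replacing the first $k$ bits of each $z_v$ by their image under $G$. If $\lambda=k-1$, the new strings have length $2k$, and we also cut each of them into halves $z_{v0}$ and $z_{v1}$. In either case the result is a $(j+1)$-array. An $L$-array has $M$ strings. Its \emph{table} is the $M$-bit string formed by their first bits.

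For generators $G_j,\dots,G_{L-1}$, consider the probability that $R$ accepts the table obtained by applying them in order to a uniformly random $j$-array. Let $\pi_j$ be the \emph{maximum} of this probability over all choices of $G_j,\dots,G_{L-1}$.

The table of a uniform $L$-array is uniform, so $\pi_L\ge1/2$. Now fix a $0$-array and any generators $G_0,\dots,G_{L-1}$. Entry $v$ of the resulting table is computed by following the path to $v$. This takes $L$ generator evaluations, $m$ selections of a $k$-bit half, and two constant gates. The size is at most $mku+3mk+2\le\sigma$, so $R$ rejects the table. Hence $\pi_0=0$.

It follows that $\pi_{j+1}-\pi_j\ge1/(2L)$ for some $j=ik+\lambda<L$. Fix generators $G^*_{j+1},\dots,G^*_{L-1}$ that attain $\pi_{j+1}$. These generators and $j$ form the advice.

The circuit $D$ takes its first $2^i$ input strings and appends $\lambda$ fresh random bits to each. If $\lambda=k-1$, it cuts each string in half. It applies $G^*_{j+1},\dots,G^*_{L-1}$ to this $(j+1)$-array and runs $R$ on the table.

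On uniform inputs the $(j+1)$-array is uniform, so $D$ accepts with probability $\pi_{j+1}$. On independent samples of $G(U_k)$, the array is distributed as the result of applying $G$ to a uniform $j$-array. The sequence $G,G^*_{j+1},\dots,G^*_{L-1}$ is one of those in the definition of $\pi_j$. So $D$ accepts with probability at most $\pi_j$.
\end{proof}

\subsection{Comparing Entropies}

Fix $s\ge2$ and $0<\delta\le1$. Let $C$ be a large absolute constant, and let $t$ be the least power of two that is at least $Cm(s/\delta)^3$. Put $k=ts$ and $K=tM$. In this subsection and the next, assume
\begin{equation}\label{e:sigma}
\sigma\ge18mk^3.
\end{equation}

\begin{lemma}\label{l:ent}
For each $n\le s$, there are randomized circuits $E_1,\dots,E_k$ of size $T+\poly(M,k)$ with the following property. Let $P$ and $Q$ be distributions on $\zo^n$ such that $P\in\Samp[s]$, each point in the support of $Q$ has probability at least $2^{-2s}$, and $H(Q)\ge H(P)+\delta$. Then for some $\ell$,
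\[\Pr[E_\ell(Q^K)=1]-\Pr[E_\ell(P^K)=1]\ge\frac1{4mk}.\]
\end{lemma}

\begin{proof}
Let $D$ be given by Lemma~\ref{l:dist} with $u=3k^2$, and let $\pi$ be its acceptance probability on uniform inputs. The circuit $E_\ell$ groups its $K$ samples into blocks $w_1,\dots,w_M\in\zo^{tn}$. It picks a uniform $\ell\times tn$ matrix $A$ over $\mathbb{F}_2$ and uniform strings $y_1,\dots,y_M\in\zo^{k+1-\ell}$. It outputs
\[D\big((Aw_1,y_1),\dots,(Aw_M,y_M)\big).\]

Given $P$ and $Q$, take $\ell=\lceil t(H(P)+\delta/2)\rceil$. Since $H(P)+\delta\le n\le s$, we have $1\le\ell\le k$. Let
\[\eta=\exp\big(-t\delta^2/(32s^2)\big),\qquad \zeta=\eta+2^{1-t\delta/8}\le3\eta.\]
With $z=ms/\delta$, we have $8mkM\zeta\le48Cz^4e^{z-Cz/32}$. For large $C$ this gives $M\zeta\le1/(8mk)$.

\medskip\noindent\emph{Samples from $Q$.} The variable $\log(1/Q(x))$, for $x\sim Q$, lies in $[0,2s]$ and has mean $H(Q)$. By Hoeffding's inequality, except with probability $\eta$, a block $w\sim Q^t$ satisfies
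\[Q^t(w)\le2^{-t(H(Q)-\delta/4)}\le2^{-(\ell+t\delta/4-1)}.\]
Conditioning on this event at most doubles probabilities. Lemma~\ref{l:lhl} with $\kappa=t\delta/8-1$ gives $\E_A\Delta(Aw,U_\ell)\le\zeta$. The blocks are independent for each fixed $A$, so
\begin{equation}\label{e:Q}
\Pr[E_\ell(Q^K)=1]\ge\pi-M\zeta.
\end{equation}

\noindent\emph{Samples from $P$.} Write a block as $w=S^t(r)$, where $r\sim U_k$ and $S^t$ consists of $t$ copies of the sampler for $P$. By Hoeffding's inequality, except with probability $\eta$,
\[P^t(w)\ge2^{-t(H(P)+\delta/4)}\ge2^{-\ell+t\delta/4}.\]
Given such a $w$, the seed $r$ is uniform on a set of size $2^kP^t(w)\ge2^{(k+1-\ell)+t\delta/4-1}$. Let $B$ be a uniform $(k+1-\ell)\times k$ matrix. Applying Lemma~\ref{l:lhl} for each such $w$ gives
\[\E_B\Delta\big((w,Br),(w,U_{k+1-\ell})\big)\le\zeta.\]
Thus, at a cost of $M\zeta$ in acceptance probability, we may replace every $y_j$ by $Br_j$, where $r_j$ is the seed of $w_j$. For fixed $A$ and $B$, the inputs of $D$ are then independent samples of
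\[G_{A,B}(r)=\big(A\cdot S^t(r),\;Br\big).\]
This map sends $k$ bits to $k+1$ bits and has size at most $k+(k+1)k\le u$. Lemma~\ref{l:dist} applies to it for every $A$ and $B$, so
\begin{equation}\label{e:P}
\Pr[E_\ell(P^K)=1]\le\pi-\frac1{2mk}+M\zeta.
\end{equation}
Subtracting \eqref{e:P} from \eqref{e:Q} completes the proof.
\end{proof}

Note that $E_\ell$ uses neither the sampler $S$ nor the matrix $B$. They occur only in the analysis.

\subsection{From Entropy to Prediction}

\begin{lemma}\label{l:boost}
For each length of $X$, there is a learner of size $\poly(M,T,s/\delta)$ with the following property. Let $P=(X,Y)\in\Samp[s]$, where $Y$ is a bit, and suppose $p(x)=\Pr[Y=1\mid X=x]$ lies in $[1/4,3/4]$ on the support of $X$. From samples of $P$, the learner outputs with probability at least $1-2^{-2s}$ a circuit $q$ with values in $[1/4,3/4]$ such that
\[\Phi(q):=\E\big[(p(X)-q(X))^2\big]\le\delta.\]
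\end{lemma}

\begin{proof}
Let $\beta$ be the largest power of two that is at most $1/(32mkK)$. Then $\beta\le\delta/32$ and $1/\beta\ge32k\ge32s$. Put $J=\beta^{-4}$, and let $h_2$ be the binary entropy function.

The learner maintains a circuit $q$ whose values are multiples of $\beta^2$ in $[1/4,3/4]$. Initially $q\equiv1/2$. Let $Q$ be the distribution of $(X,Y')$, where $Y'$ is $1$ with probability $q(X)$. The learner can turn a sample of $P$ into a sample of $Q$. For a function $\varphi$ with values in $[-1,1]$, define
\[\cor(\varphi)=\E\big[\varphi(X)(p(X)-q(X))\big]=\E\big[\varphi(X)(Y-q(X))\big].\]
The second expression can be estimated from samples. The learner runs at most $\beta^{-2}$ rounds of the following steps, using fresh samples each time.

\begin{enumerate}
\item Form a candidate $\varphi_0$ by rounding $h_2'(q(x))/2$ to a multiple of $\beta$, with error at most $\beta$. Since $|h_2'|\le\log3$ on $[1/4,3/4]$, its values lie in $[-1,1]$.
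\item For each $\ell\le k$, form $J$ independent candidates as follows. Choose $i\in[K]$ uniformly. Hard-wire into $E_\ell$ samples of $Q$ in the positions before $i$, samples of $P$ in the positions after $i$, and random coins. This leaves a deterministic circuit $E'(x,y)$. The candidate is $\varphi(x)=E'(x,0)-E'(x,1)$.
\item Estimate $\cor$ for all candidates from $J$ samples. If some candidate $\varphi$ has estimate at least $3\beta$, replace $q$ by $q+\beta\varphi$, clipped to $[1/4,3/4]$. Otherwise stop and output $q$.
\end{enumerate}

\begin{claim}\label{cl:cand}
If $\Phi(q)>\delta$, then some candidate has $\cor(\varphi)\ge4\beta$, except with probability $(1-4\beta)^J$.
\end{claim}

To prove the claim, first suppose $\E[h_2'(q)(p-q)]\ge\delta$. Then $\cor(\varphi_0)\ge\delta/2-\beta\ge4\beta$.

Suppose instead that $\E[h_2'(q)(p-q)]<\delta$. Since $h_2''\le-4$, we have $h_2(p)\le h_2(q)+h_2'(q)(p-q)-2(p-q)^2$. The distributions $P$ and $Q$ have the same marginal on $X$, so
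\[H(Q)-H(P)=\E[h_2(q)-h_2(p)]\ge2\Phi(q)-\E[h_2'(q)(p-q)]>\delta.\]
Each point in the support of $Q$ has probability at least $2^{-s}/4\ge2^{-2s}$. Let $\ell$ be given by Lemma~\ref{l:ent}. For a candidate formed from $E_\ell$,
\[\E_Q[E']-\E_P[E']=\E\big[(q(X)-p(X))(E'(X,1)-E'(X,0))\big]=\cor(\varphi).\]
Averaged over the construction of $E'$, the left side telescopes over $i$ to
\[\frac{\Pr[E_\ell(Q^K)=1]-\Pr[E_\ell(P^K)=1]}{K}\ge\frac1{4mkK}\ge8\beta.\]
As $\cor(\varphi)\le1$, each of these $J$ candidates has $\cor(\varphi)\ge4\beta$ with probability at least $4\beta$. This proves the claim.

\medskip
By Hoeffding's inequality, an estimate is off by more than $\beta$ with probability at most $2e^{-J\beta^2/2}$. So, except with probability
\[\beta^{-2}\Big((1-4\beta)^J+2(kJ+1)e^{-J\beta^2/2}\Big)\le2^{-2s},\]
all estimates are accurate to within $\beta$, and the conclusion of Claim~\ref{cl:cand} holds in every round with $\Phi(q)>\delta$. Assume this. The learner then stops only when $\Phi(q)\le\delta$.

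Every update uses a candidate with $\cor(\varphi)\ge2\beta$. Clipping does not move $q$ away from $p$, so an update lowers $\Phi$ by at least $2\beta\cor(\varphi)-\beta^2\ge3\beta^2$. Initially $\Phi\le1/16$. Hence the learner stops within $\beta^{-2}$ rounds.

It remains to bound the size of $q$. A candidate from Step 2 consists of two copies of $E_\ell$ with constants as their other inputs, and it does not contain the circuit for $q$. The candidate $\varphi_0$ is a table lookup, with at most $\beta^{-2}$ entries, on the output of the existing circuit for $q$. So each update \emph{adds} $\poly(M,T,s/\delta)$ gates. The whole procedure runs in time $\poly(M,T,s/\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:learn}]
For each $i\le n$, transform a sample $x\sim P$ into $(x_{<i},y)$. Here $y=x_i$ with probability $1/2$, and otherwise $y$ is a fresh uniform bit. This distribution lies in $\Samp[s+3]$, and its conditional probability is $p=1/4+p_i/2\in[1/4,3/4]$.

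Apply Lemma~\ref{l:boost} with $s+3$ in place of $s$ and with $\delta=\eps/4$. Condition \eqref{e:sigma} holds if $a$ is large enough. From the output $q$, set $q_i=2q-1/2$. Then $\E(q_i-p_i)^2=4\Phi(q)\le\eps$. The total failure probability is at most $n2^{-2s}\le2^{-s}$. Apart from $R$, the only non-uniformity is the advice of Lemma~\ref{l:dist}, which has length $\poly(ms/\eps)$.
\end{proof}

\section{The Relativization Barriers}

An oracle gate of fan-in $\ell$ contributes $\ell$ to the size. A circuit of size $\sigma$ thus makes at most $\sigma$ queries, each of length at most $\sigma$. There are $2^{O(\sigma\log\sigma)}$ such circuits on at most $\sigma$ inputs. Both oracles $\cO$ have two parts, selected by the first bit of the query. The part $\cA$ is random. The part $\cB$ is the natural property, and $\cB_m$ is its restriction to strings of length $2^m$. All other queries are answered by $0$.

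\subsection{Worst-Case MCSP}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
Let $p_n=w(n)^{-1/2}$. Let $\cA_n$ be a matrix with rows indexed by $\kappa\in\zo^{n^2}$ and columns by $x\in\zo^n$, whose entries are independently $1$ with probability $p_n$. Put
\[\sigma(m)=\Big\lfloor\min\Big(\{2^{m/10}\}\cup\{p_n^{-1/2}:n^3>m\}\Big)\Big\rfloor=m^{\omega(1)}.\]

Given $m$, write $\sigma=\sigma(m)$, and call a position of $\cA_n$ \emph{high} if $n^3>m$. A set $Z$ is \emph{admissible} if it consists of at most $\sigma^2$ high positions, each of length at most $\sigma$. Let $\cO[Z]$ agree with $\cO$, except that on high positions it is the indicator of $Z$.

Define $\cB_m(y)=1$ if and only if $y$ has relative distance more than $1/4$ from $\ttable(C^{\cO[Z]})$, for every $m$-input circuit $C$ of size $\sigma$ and every admissible $Z$. These circuits query $\cB_{m'}$ only for $m'<m$. By induction, $\cB_m$ is well defined and depends only on the matrices $\cA_n$ with $n^3\le m$.

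\medskip\noindent\emph{Largeness.} There are $2^{O(\sigma^3)}=2^{o(2^m)}$ pairs $(C,Z)$, and each excludes a set of measure at most $e^{-2^m/8}$. So $\cB_m$ accepts almost all strings.

\medskip\noindent\emph{Usefulness.} Fix a large $m$, a circuit $C$ of size $\sigma$, and all $\cA_n$ with $n^3\le m$. Consider the following process. Start with $Z=\emptyset$, and repeat $\sigma^2$ times: evaluate $C^{\cO}$ on a random input, and if it queries a high position outside $Z$ that has value $1$, add the first such position to $Z$.

If $C^{\cO}(x)\ne C^{\cO[Z]}(x)$, the evaluation on $x$ queries such a position. So if $\cB_m$ accepts $\ttable(C^{\cO})$, every repetition enlarges $Z$ with probability at least $1/4$. In that case the final set has size at least $j=\lceil\sigma^2/8\rceil$ with probability at least $1/8$.

On the other hand, the process queries at most $\sigma^3$ high positions. Over a random $\cA$, each new one has value $1$ with probability at most $\sigma^{-2}$. Hence the process finds $j$ ones with probability at most $\binom{\sigma^3}{j}\sigma^{-2j}\le(8e/\sigma)^j$. It follows that
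\[\Pr_{\cA}\big[\cB_m(\ttable(C^{\cO}))=1\big]\le8(8e/\sigma)^{\sigma^2/8}.\]
The sum over all $C$ is at most $2^{-m}$. By the Borel--Cantelli lemma, almost surely $\cB_m$ is useful against size $\sigma(m)$ for all large $m$.

\medskip\noindent\emph{Hardness.} Fix a large $n$ and an oracle circuit $F$ on $N$ inputs of size $S=\lfloor2^{n^{3/2}}\rfloor$. It queries $\cB_m$ only for $m<n^3$, and these answers do not depend on $\cA_n$. Fix all the other matrices.

Every row of $\cA_n$ has an oracle circuit of size $n^2+n+3\le n^3$, so it is a YES instance. A fresh $p_n$-biased string $y\in\zo^N$ takes each value with probability at most $e^{-p_nN}$. There are $2^{O(nN/w(n))}=2^{o(p_nN)}$ circuits of size $N/w(n)$. So, for every oracle, $y$ is a NO instance with probability at least $0.9$.

We bound the probability that $F$ is correct by a repeated game, a device used against non-uniform circuits in \cite{Imp11}. The game has $S^2$ rounds. In each round, draw a uniform row index $\kappa$, a fresh $p_n$-biased $y$, and a uniform bit $b$. Run $F$ on row $\kappa$ if $b=1$, and on $y$ if $b=0$. The round is won if $F$ outputs $b$. If $F$ solves the promise problem, all rounds are won with probability at least $0.9^{S^2}$.

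Now let $\cA_n$ be random. After each round, reveal $\kappa$, $y$, $b$, and all rows that were queried or used as input. At most $S^2(S+1)$ rows are ever revealed. Given the history, the other rows remain independent and $p_n$-biased. If $\kappa$ is unrevealed, overwriting row $\kappa$ by $y$ therefore preserves the distribution of the oracle. It changes the output of $F$ on $y$ only if $F$ queries that row. Since $\kappa$ is independent of $\cA_n$ and $y$, this has probability at most $S2^{-n^2}$.

The acceptance probabilities for $b=0$ and $b=1$ thus differ by at most $(S^2+1)(S+1)2^{-n^2}=o(1)$. So each round is won with conditional probability at most $0.6$, and
\[\Pr_{\cA}[F\text{ solves the problem}]\le(0.6/0.9)^{S^2}.\]
The sum over the $2^{O(S\log S)}$ circuits $F$ is at most $2^{-n}$. Almost surely, no such circuit is correct for any large $n$.
\end{proof}

\subsection{Uniform Learners}

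\begin{proof}[Proof of Theorem~\ref{t:unif}]
Let $n_1$ be a large constant and $n_{i+1}=2^{n_i}$. Call these numbers \emph{levels}. For each level $n$, choose $\kappa_n\in\zo^n$ and $g_n\colon\zo^n\to\zo$ uniformly. For $\kappa,x\in\zo^n$, set $\cA(\kappa,x)=g_n(x)$ if $\kappa=\kappa_n$, and $\cA(\kappa,x)=0$ otherwise. Then $g_n\in\Circuit^{\cO}[3n]$.

Let $\sigma(m)=\lfloor2^{(\log m)^2}\rfloor$ and $\tau_m=2^{-2^{m/2}}$. If $\sigma(m)<n_1$, let $\cB_m$ reject everything. Otherwise let $n(m)$ be the largest level that is at most $\sigma(m)$, and define $\cB_m$ by recursion on $m$ as follows. A string $y\in\zo^{2^m}$ is \emph{easy} if it is the truth table of an $\cO$-circuit of size $\sigma(m)$. It is \emph{likely} if it is easy with probability at least $\tau_m$ when level $n(m)$ is redrawn and the lower levels are kept. Let $\cB_m$ accept exactly the strings that are neither easy nor likely.

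Then $\cB_m$ depends only on levels up to $n(m)$, and being likely does not depend on level $n(m)$. With $\sigma=\sigma(m)$, at most $2^{O(\sigma\log\sigma)}/\tau_m$ strings are easy or likely. So $\cB$ is a natural property useful against size $\sigma(m)=m^{\omega(1)}$.

\medskip\noindent\emph{The ideal run.} Fix a learner, a large level $n$, and all lower levels. Write $(\kappa,g)=(\kappa_n,g_n)$. Run the learner on examples of $g$ at a list $X$ of at most $2^{n/4}$ random points, and evaluate its hypothesis at a random $x^*$. This takes at most $2^{n/4+1}$ oracle queries. Queries to $\cB_m$ have $m\le n/4$, and no answer depends on a higher level.

In the \emph{ideal run}, answer queries to level $n$ of $\cA$ by $0$. When $n(m)=n$, answer $\cB_m(y)$ by $1$ if and only if $y$ is not likely. The ideal run depends only on $X$, $g|_X$, $x^*$ and the coins. It therefore predicts $g(x^*)$ with probability at most $1/2+o(1)$. The real run differs from it only if the ideal run queries the key $\kappa$, which has probability $o(1)$, or queries a string that is easy but not likely, at some $m$ with $n(m)=n$.

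\medskip\noindent\emph{Easy strings that are not likely.} Fix $m\le n/4$ with $n(m)=n$, so that $\sigma=\sigma(m)\ge n$. Fix a circuit $C$ of size $\sigma$ and the index of a query. Let $y$ be that query in the ideal run if it has length $2^m$ and is not likely, and let $y=\bot$ otherwise.

The circuit $C$ queries $\cB_{m'}$ only for $m'\le(\log n)^2$. For these, $\sigma(m')<n$, so the answers do not depend on level $n$. Computing the table $\ttable(C^{\kappa,g})$ thus reads $g$ on a set $Z$ of at most $2^m\sigma\le2^{n/3}$ points. This set is independent of $X$, so
\[\Pr\big[|Z\cap X|\ge\sigma^2\big]\le\big(2^{n/4+n/3-n}\big)^{\sigma^2}\le2^{-\sigma^2}.\]
Obtain $g'$ from $g$ by redrawing its values on $X$. The pair $(\kappa,g')$ is uniform and independent of $y$, so $\Pr[\ttable(C^{\kappa,g'})=y]\le\tau_m$. When $|Z\cap X|<\sigma^2$, the functions $g'$ and $g$ agree on $Z$ with probability at least $2^{-\sigma^2}$, and then they give the same table. Therefore
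\[\Pr\big[\ttable(C^{\kappa,g})=y\big]\le2^{-\sigma^2}+2^{\sigma^2}\tau_m.\]
Since $\sigma\ge n$ and $\sigma^2=o(2^{m/2})$, the sum of this bound over all circuits, queries and values of $m$ is $o(1)$.

\medskip
The real run thus predicts $g(x^*)$ with probability at most $1/2+o(1)$. A learner with error $1/10$ and confidence $2/3$ predicts it with probability at least $0.6$. By Markov's inequality, whatever the lower levels are, the learner succeeds on $g_n$ for at most a $0.9$ fraction of the choices of level $n$. This event does not depend on higher levels. So the learner almost surely fails at infinitely many levels. There are countably many learners, and some oracle defeats them all.
\end{proof}

\end{document}
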